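\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{exam}[equation]{Example}
\newenvironment{hypo}{\medskip\begin{quotation}\noindent{\bf Hypothesis.}\ \itshape}{\end{quotation}\medskip}

\def\ZM{{\mathbb Z}}\def\CM{{\mathbb C}}\def\RM{{\mathbb R}}\def\FM{{\mathbb F}}
\def\Bb{{\mathbf B}}\def\Gb{{\mathbf G}}\def\Jb{{\mathbf J}}\def\Lb{{\mathbf L}}
\def\Sb{{\mathbf S}}\def\Tb{{\mathbf T}}\def\Ub{{\mathbf U}}\def\Zb{{\mathbf Z}}
\def\AC{{\mathcal A}}\def\FC{{\mathcal F}}\def\OC{{\mathcal O}}
\def\aG{{\mathfrak a}}\def\bG{{\mathfrak b}}\def\eG{{\mathfrak e}}\def\gG{{\mathfrak g}}
\def\jG{{\mathfrak j}}\def\kG{{\mathfrak k}}\def\mG{{\mathfrak m}}\def\nG{{\mathfrak n}}
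\def\uG{{\mathfrak u}}
\def\a{\alpha}\def\b{\beta}\def\l{\lambda}\def\D{\Delta}\def\o{\omega}
\def\simp{{\mathrm{sc}}}
\def\SL{{\mathbf{SL}}}\def\SO{{\mathbf{SO}}}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\res}{res}

\begin{document}

\title{Fusion rings of simply connected groups are complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The level $k$ fusion ring of a simply connected quasi-simple group of rank $r$ is a
quotient of a polynomial ring in $r$ variables over $\ZM$. We prove that the kernel is
generated by $r$ elements, for every type and every level. This is the complete
intersection form of Gepner's conjecture. The non-simply-laced types are reached through
the action of the centre on a simply-laced affine Dynkin diagram. The same action shows
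that, among the other isogeny types, only the odd special orthogonal groups have this
property.
\end{abstract}

\maketitle

\section{Preliminaries and notation}

\subsection{Notation}
Let $\Gb$ be a quasi-simple algebraic group over $\CM$ with maximal torus $\Tb$. Let
$\Gb_\simp$ be its simply connected cover and $\Tb_\simp$ the inverse image of $\Tb$. We
write $W$ for the Weyl group, $\Phi$ for the root system, $\D$ for a basis of $\Phi$, and
$r=|\D|$. The Coxeter number is $h$ and the dual Coxeter number is $h^\vee$. The root and
weight lattices are $Q$ and $P$, so that $Q\subset X(\Tb)\subset P$. In simply-laced types
every root counts as long. We set ${}^gx=gxg^{-1}$.

Let $R(\Gb)=\ZM[X(\Tb)]^W$ be the character ring. We denote by $\chi_\l$ the irreducible
character of highest weight $\l$, by $(\varpi_\a)_{\a\in\D}$ the fundamental weights, and we
abbreviate $\chi_{\varpi_\a}$ to $\chi_\a$. The ring $R(\Gb_\simp)$ is the polynomial ring
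on the $\chi_\a$. It is graded by $P/Q$, and $R(\Gb)$ is the sum of the components whose
degree lies in $X(\Tb)/Q$.

\subsection{Fusion rings}
For an integer $k\ge0$, let $\Sigma_k$ be the set of $t\in\Tb_\simp$ such that
$$\a(t)\ne1\ \text{ for every root }\a,\qquad
\a(t)^{k+h^\vee}=1\ \text{ for every long root }\a.$$
This finite set is stable under $W$, under the centre and under field automorphisms of
$\CM$. The {\it fusion ideal} $I_k(\Gb)$ consists of the elements of $R(\Gb)$ which vanish on
$\Sigma_k$, and we put
$$\FC_k(\Gb)=R(\Gb)/I_k(\Gb).$$
By the Verlinde formula, $\FC_k(\Gb_\simp)$ is the usual level $k$ fusion ring (see \cite{Be}
or \cite[Chapter 4]{Ku}). The images of the $\chi_\l$ with $\l$ of level at most $k$ form a
$\ZM$-basis. For two such weights, the coefficient of $1$ in $\chi_\l\chi_{\l'}$ is $1$ if the
two representations are dual, and $0$ otherwise.

The ideal $I_k(\Gb_\simp)$ is homogeneous, so $\FC_k(\Gb)$ is the subring spanned by the basis
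elements with $\l\in X(\Tb)$. Taking the coefficient of $1$ in a product gives an
isomorphism of $\FC_k(\Gb)$-modules
\begin{equation}\label{selfdual}
\FC_k(\Gb)\simeq\Hom_\ZM(\FC_k(\Gb),\ZM).
\end{equation}
The definition also gives a way to recognize the fusion ideal.

\begin{lem}\label{recognize}
Let $I$ be an ideal of $R=R(\Gb_\simp)$ whose set of zeros in $\Tb_\simp$ is $\Sigma_k$. If
$R/I$ is torsion-free and $\CM\otimes R/I$ is reduced, then $I=I_k(\Gb_\simp)$.
\end{lem}

\subsection{Gepner's conjecture}
A ring which is free of finite rank over $\ZM$ is a {\it complete intersection} if it has the
form $\ZM[x_1,\dots,x_n]/(f_1,\dots,f_n)$. It is a {\it local complete intersection} if each
of its local rings is the quotient of a regular local ring by a regular sequence.

Gepner \cite{Ge} found that in type $A$ the fusion ideal is generated by the $r$ partial
derivatives of one polynomial, and conjectured that other fusion rings have such
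presentations. Type $C$ was settled in \cite{BMRS, GS}. The difficulty lies in the integral
structure: over $\CM$ the fusion ring is a product of fields. Bouwknegt and Ridout \cite{BR}
showed that the potentials of types $A$ and $C$ have no direct analogue in the other types.

It has remained open whether $\FC_k(\Gb_\simp)$ is at least a complete intersection. This
property was assumed in Braun's computation of the twisted $K$-theory of compact groups
\cite{Br}. Douglas \cite{D1, D2} obtained presentations in all types, with a number of
relations that is bounded independently of $k$ but is in general larger than $r$. Other
generating sets are studied in \cite{AS, BK}. T.~B.~Andersen \cite{An} proved the complete
intersection property in rank $2$. As far as we know, it had not been established for all
levels in any type of rank at least $3$ other than $A$ and $C$.

\begin{theo}\label{main}
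Let $\Gb$ be quasi-simple of rank $r$.
\begin{itemize}
\item[(a)] If $\Gb$ is simply connected or isomorphic to $\SO_{2r+1}$, then $R(\Gb)$ is a
polynomial ring in $r$ variables and $I_k(\Gb)$ is generated by $r$ elements for every
$k\ge0$. In particular $\FC_k(\Gb)$ is a complete intersection.
\item[(b)] In all other cases there are infinitely many $k$ for which $\FC_k(\Gb)$ is not a
local complete intersection.
\end{itemize}
\end{theo}

We do not decide whether the generators in (a) can be chosen to be the derivatives of a
potential, and our proof does not give formulas for them. The following example is the model
for the simply-laced case.

\begin{exam}
Let $\Gb=\SL_n$ and let $x$ be the companion matrix of the generic monic polynomial $f$ of
degree $n$ with constant term $(-1)^n$. The matrix $x^{k+n}$ is scalar exactly when the
remainder of $X^{k+n}$ modulo $f$ is constant. This amounts to $n-1$ equations on the
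coefficients of $f$, and they generate $I_k(\Gb)$ (compare Theorem \ref{laced}).
\end{exam}

In \S\ref{regular} the companion matrices are replaced by Steinberg's section. The idea of
viewing the fusion ring as an intersection of two sections of a scheme of regular centralizers
is suggested by the work over $\CM$ of Bezrukavnikov, Finkelberg and Mirkovi\'c \cite{BFM} and
of Teleman \cite{Te}. This argument only covers simply-laced groups.

The rest rests on the method by which Bonnaf\'e \cite{Bo} classified quasi-isolated elements.
The centre acts on the affine Dynkin diagram, and the components of the centralizer of a
semisimple element are the symmetries which preserve its affine coordinates. In \S\ref{folding}
we identify each non-simply-laced fusion ring, over $\ZM$, with a fixed locus of this action.
The resulting folding of diagrams also appears in \cite{BoFM, Sc}, and related identities
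between complex character values are known as fixed point factorization \cite{BG}. In
\S\ref{others} the same fixed points produce the counterexamples of (b).

\subsection{Local and global generators}

\begin{lem}\label{commutative}
Let $R=\ZM[x_1,\dots,x_r]$, let $I$ be an ideal of $R$ and let $\FC=R/I$. Assume that
$\FC/p\FC$ is finite for every prime $p$, and that $I_\mG$ is generated by $r$ elements for
every maximal ideal $\mG\supset I$.
\begin{itemize}
\item[(a)] These elements form a regular sequence and $\FC$ is torsion-free.
\item[(b)] If moreover $\FC$ is non-zero, finite over $\ZM$ and isomorphic to
$\Hom_\ZM(\FC,\ZM)$ as an $\FC$-module, then $I$ is generated by $r$ elements.
\end{itemize}
\end{lem}

\begin{proof}
(a) The ideal $\mG$ contains a prime number $p$, and $R_\mG$ is regular of dimension $r+1$.
The $r$ generators followed by $p$ form a system of parameters, hence a regular sequence. So
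$p$ is not a zero divisor in $\FC_\mG$, and the other prime numbers are units there.

(b) By (a), $I/I^2$ is a projective $\FC$-module of rank $r$. Duality for a regular immersion
\cite[Chapter III, \S\S7--8]{Ha} gives
$$\Hom_\FC(\Lambda^r(I/I^2),\FC)\simeq\Ext^r_R(\FC,R)\simeq\Hom_\ZM(\FC,\ZM)\simeq\FC.$$
Over a noetherian ring of dimension $1$, a projective module of constant rank with trivial
determinant is free. So $I/I^2$ is free of rank $r$.

For $r\ge3$ we use Mandal's form \cite{Ma} of a theorem of Mohan Kumar \cite{MK}: {\it if $A$ is
noetherian, if the ideal $I\subset A[x]$ contains a monic polynomial, and if $I/I^2$ is generated
by $n\ge\dim(A[x]/I)+2$ elements and no fewer, then $I$ is generated by $n$ elements.} It applies
because $\FC$ is finite over $\ZM$.

For $r=2$, the ideal $I$ has projective dimension at most $1$ and
$\Ext^1_R(I,R)=\Ext^2_R(\FC,R)$ is cyclic. By Serre's lemma, a generator defines an extension
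$0\to R\to M\to I\to0$ with $M$ projective of rank $2$. By the Quillen--Suslin theorem $M$ is
free. For $r=1$, the ideal $I$ is invertible in a factorial ring, so it is principal.
\end{proof}

\section{Regular elements of finite order}\label{regular}

\begin{hypo}
In this section $\Gb$ is simply connected. The letter $\Gb$ also denotes the corresponding
split group scheme over $\ZM$, and $R=R(\Gb)$.
\end{hypo}

Let $\Bb=\Ub\Tb$ be the Borel subgroup defined by $\D$, let $\Ub^-$ be opposite to $\Ub$, and let
$\Zb$ be the scheme-theoretic centre. A bar denotes the image in the adjoint group $\bar\Gb$,
which acts on $\Gb$ by conjugation.

\subsection{Steinberg's section}
Split $\D$ into two sets of pairwise orthogonal roots. Let $c_+$ and $c_-$ be the products of
the corresponding reflections, and let $c=c_+c_-$. Lift $c$ to $\dot c\in\Gb(\ZM)$ and put
$$\Sb=(\Ub\cap{}^{\dot c}\Ub^-)\,\dot c.$$
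Over any algebraically closed field, restriction to $\Sb$ is an isomorphism from the algebra of
class functions of $\Gb$ onto the coordinate ring of $\Sb$ \cite[Theorem 7.9]{St}. The
characters of the Weyl modules therefore define a morphism $\Sb\to\Spec R$ of smooth
$\ZM$-schemes which is an isomorphism on each geometric fibre. Hence it is an isomorphism, and we
identify $R$ with $\ZM[\Sb]$.

Write $c=s_1\cdots s_r$. Then $1-c$ sends the $i$-th fundamental coweight to
$s_1\cdots s_{i-1}(\a_i^\vee)$, and these vectors form a basis of the coroot lattice. So
$$\delta:\bar\Tb\longrightarrow\Tb,\qquad \bar t\longmapsto t\,({}^ct)^{-1}$$
is an isomorphism of tori over $\ZM$. For $u\in\Ub$ we have
\begin{equation}\label{conj}
{}^{\bar t}(u\dot c)={}^{\bar t}u\;\delta(\bar t)\,\dot c.
\end{equation}
For $z\in\Zb$ put $\gamma(z)=\delta^{-1}(z^{-1})$. By \eqref{conj}, the formula
$z*x=z\cdot{}^{\gamma(z)}x$ defines an action of the group scheme $\Zb$ on $\Sb$. Since
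$\chi_\l(z*x)=\l(z)\chi_\l(x)$, this action corresponds to the grading of $R$ by $P/Q$.

\subsection{Centralizers}
Consider the affine scheme
$$\Jb=\{(x,g)\in\Sb\times\bar\Gb\mid {}^gx=x\},$$
on which $\Zb$ acts by $z*(x,g)=(z*x,{}^{\gamma(z)}g)$. For each $n\ge0$, the projection
$\Jb\to\Sb$ has the $\Zb$-equivariant section
$$e_n:x\longmapsto(x,\bar x^n).$$
Let $\eG\subset\ZM[\Jb]$ be the ideal of the section $e_0$ and let $\o=\eG/\eG^2$. This is a
finitely generated $R$-module, graded by $P/Q$.

We need to know that $\o$ is projective, including at the bad primes. This is a smoothness
property of regular centralizers, for which see \cite[\S4]{St} and \cite{Co}. We give a direct
proof, using sequences of Borel subgroups in the manner of Lusztig \cite{Lu}.

\begin{lem}\label{gallery}
Let $\FM$ be an algebraically closed field and let $x\in\Sb(\FM)$. Let $\gG$, $\bG$, $\uG$ be the
Lie algebras of $\Gb$, $\Bb$, $\Ub$ over $\FM$. Then $x$ fixes no non-zero vector of $\uG$, and
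no non-zero linear form on $\gG$ which vanishes on $\bG$.
\end{lem}

\begin{proof}
The Borel subgroups $\Bb_0=\Bb$ and $\Bb_2={}^x\Bb$ are in relative position $c$. There is a
Borel subgroup $\Bb_1$ such that $(\Bb_0,\Bb_1)$ and $(\Bb_1,\Bb_2)$ are in relative positions
$c_+$ and $c_-$. Put $\Bb_{i+2}={}^x\Bb_i$, and let $\bG_i$ and $\uG_i$ be the Lie algebras of
$\Bb_i$ and of its unipotent radical. The lengths of $c_+$ and $c_-$ add up, so
$$\uG_0\cap\uG_2\subset\uG_1,\qquad \bG_1\subset\bG_0+\bG_2.$$
Hence a fixed vector of $\uG_0$ lies in every $\uG_i$, and a fixed linear form vanishing on
$\bG_0$ vanishes on every $\bG_i$.

The alternating product $c_+c_-c_+\cdots$ with $h$ factors is the longest element of $W$, and
the lengths add up \cite[Chapter V, \S6, Exercise 2]{Bk}. So $\Bb_0$ and $\Bb_h$ are opposite.
Thus $\uG_0\cap\uG_h=0$ and $\bG_0+\bG_h=\gG$.
\end{proof}

\begin{prop}\label{projective}
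The $R$-module $\o$ is projective of rank $r$.
\end{prop}

\begin{proof}
Since $R$ is reduced, it suffices to show that every geometric fibre of $\o$ has dimension $r$.
Keep the notation of Lemma \ref{gallery}, and let $\bar\gG$, $\bar\bG$, $\bar\uG$ be the Lie
algebras of $\bar\Gb$, $\bar\Bb$, $\bar\Ub$. Let $D:\bar\gG\to\gG$ be the differential at $1$ of
$g\mapsto{}^gx\cdot x^{-1}$. Its composition with the natural map $\gG\to\bar\gG$ is the
endomorphism $1-\Ad x$ of $\gG$.

The fibre of $\o$ at $x$ is dual to $\Ker D$, which is the Lie algebra of the scheme-theoretic
centralizer of $x$ in $\bar\Gb$. Every centralizer has dimension at least $r$, so we must show
that $\dim\Ker D\le r$.

The $\bar\Bb$-orbit of $x$ lies in the Bruhat cell $\Bb x\Bb$. Therefore
$D(\bar\bG)\subset\bG+{}^x\bG$, and $D$ induces a map
$$D':\bar\gG/\bar\bG\longrightarrow\gG/(\bG+{}^x\bG).$$
A linear form on the target which vanishes on the image of $D'$ is a linear form on $\gG$
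vanishing on $\bG$ and on $(1-\Ad x)\gG$. It is zero by Lemma \ref{gallery}. So $D'$ is
surjective. Its source has dimension $|\Phi|/2$ and its target has dimension $|\Phi|/2-r$, whence
$\dim\Ker D'=r$.

It remains to check that $\bar\bG\cap\Ker D=0$. Compose the orbit map $\bar\Bb\to\Ub\Tb\dot c\,\Ub$
with the morphism $ut\dot cu'\mapsto t$. By \eqref{conj}, the result is the projection
$\bar\Bb\to\bar\Tb$ followed by the isomorphism $\delta$. Hence
$\bar\bG\cap\Ker D\subset\bar\uG$. The natural map $\uG\to\bar\uG$ is bijective, so an element of
this intersection comes from a vector of $\uG$ fixed by $x$. It is zero by Lemma \ref{gallery}.
\end{proof}

\subsection{Simply-laced groups}

\begin{theo}\label{laced}
Assume that $\Gb$ is simply laced. Then $I_k(\Gb)$ is the ideal of the closed subscheme
$$\{x\in\Sb\mid \bar x^{\,k+h}=1\}$$
of $\Sb$, and there is a surjection of graded $R$-modules $\o\to I_k(\Gb)/I_k(\Gb)^2$.
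\end{theo}

\begin{proof}
Put $n=k+h=k+h^\vee$ and let $I$ be the ideal of this subscheme. The section $e_n$ gives a
surjective morphism of graded $R$-algebras $\ZM[\Jb]\to R$ which maps $\eG$ onto $I$. It
induces a graded surjection $\o\to I/I^2$. By Proposition \ref{projective} and Nakayama's lemma,
$I_\mG$ is generated by $r$ elements for every maximal ideal $\mG\supset I$.

Let $\FM$ be algebraically closed. If $x\in\Sb(\FM)$ satisfies $\bar x^n=1$, then so does its
semisimple part, which therefore lies in one of finitely many conjugacy classes. The class of the
semisimple part determines the values of the characters at $x$, hence $x$ itself. So $R/I$ has
finitely many $\FM$-points. By Lemma \ref{commutative} (a), $R/I$ is torsion-free.

Now take $\FM=\CM$. The elements of $\Sb(\CM)$ are regular, by the proof of Proposition
\ref{projective}, and each regular semisimple class meets $\Sb(\CM)$. An element with
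$\bar x^n=1$ is semisimple. So the zeros of $I$ in $\Tb$ are the regular elements $t$ with
$\bar t^n=1$, that is, the elements of $\Sigma_k$.

Finally, let $x_\varepsilon$ be a point of $\Spec R/I$ with values in
$\CM[\varepsilon]/(\varepsilon^2)$. The conjugation map $\Gb\times\Tb\to\Gb$ is smooth over the
regular semisimple locus, so $x_\varepsilon$ is conjugate to a point $t_\varepsilon$ of $\Tb$.
The equation $\bar t_\varepsilon^{\,n}=1$ forces $t_\varepsilon$ to be constant. Then all
characters are constant on $x_\varepsilon$, so $x_\varepsilon$ is constant. Hence $\CM\otimes R/I$
is reduced, and Lemma \ref{recognize} gives $I=I_k(\Gb)$.
\end{proof}

\section{Elements with disconnected centralizer}\label{folding}

\begin{hypo}
In this section $\Gb$ is simply connected and not simply laced, and $R=R(\Gb)$.
\end{hypo}

\subsection{The fixed locus of a central subgroup}
Table I, at the end of the paper, attaches to $\Gb$ a simply connected simply-laced group
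$\hat\Gb$ and a central subgroup $\mu$ of prime order $m$. Objects attached to $\hat\Gb$ carry a
hat. In every case $\hat h=mh^\vee$.

Let $\D_0$ be the set of $\a\in\hat\D$ such that $\varpi_\a$ is trivial on $\mu$, and let
$\D_1=\hat\D\setminus\D_0$. The action of $\mu$ grades $\hat R=R(\hat\Gb)$ by $\ZM/m\ZM$, and
this is the only grading used in this section. The homogeneous elements of non-zero degree
generate the ideal
$$\aG=(\chi_\a\mid\a\in\D_1).$$

The complex points of $\hat R/\aG$ are the semisimple classes which are stable under
multiplication by $\mu$. By \cite[Corollary 2.8]{Bo}, these are the classes whose image in
$\hat\Gb/\mu$ has a disconnected centralizer. By \cite[Proposition 3.13]{Bo}, a rational point of
the alcove gives such a class exactly when its affine coordinates are constant on the
$\mu$-orbits of the affine Dynkin diagram. This condition defines a simplex with one vertex for
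each orbit, and the vertices are quasi-isolated elements of $\hat\Gb/\mu$ \cite[Theorem 4.5]{Bo}.

\begin{exam}
If $\hat\Gb$ has type $E_6$, the simplex is a triangle. Its vertices come from the orbits
$\{\a_0,\a_1,\a_6\}$, $\{\a_2,\a_3,\a_5\}$ and $\{\a_4\}$, and have orders $3$, $6$ and $3$
\cite[Table III]{Bo}. Dividing by $m=3$ gives $1$, $2$, $1$, the comarks of $G_2$.
\end{exam}

We shall prove that this locus is the space of semisimple classes of $\Gb$, and that the
identification holds over $\ZM$. Let $E=\RM\otimes\hat P$, with the invariant scalar product for
which $(\a,\a)=2$ on roots. Let $E_1$ be the span of $\D_1$ and let $E_0=E_1^\perp$. From now on
a bar denotes the orthogonal projection $E\to E_0$.

Table I shows that $\D_1$ is a union of components of type $A_{m-1}$, and that each
$\a\in\D_0$ is of one of two kinds.
\begin{itemize}
\item[(i)] The root $\a$ is orthogonal to $\D_1$. Then $\bar\a=\a$.
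\item[(ii)] The component of $\a$ in $\D_1\cup\{\a\}$ has type $A_{2m-1}$, and $\a$ is its middle
node. Then $(\bar\a,\bar\a)=2/m$.
\end{itemize}
Let $\a\ne\b$ in $\D_0$. Then $(\bar\a,\bar\b)$ equals $-1$ if $\a$ and $\b$ are adjacent, $-1/2$
if they have a common neighbour in $\D_1$, and $0$ otherwise. From these values one reads that
$(\bar\a)_{\a\in\D_0}$ is a basis of a root system dual to that of $\Gb$.

We take the $\bar\a$ as the simple coroots of $\Gb$. The fundamental weights of $\Gb$ are then the
$\varpi_\a$ with $\a\in\D_0$, so that $P=\hat P\cap E_0$ and $r=|\D_0|$. The simple roots of
$\Gb$ are
$$\a'=\bar\a\ \text{ in case (i)},\qquad \a'=m\bar\a\ \text{ in case (ii)}.$$
The long ones are those of kind (ii), and the long roots of $\Gb$ span the lattice
$\sum_{\a\in\D_0}\ZM\,m\bar\a$.

In case (i) let $w_\a=s_\a$. In case (ii) let $w_\a$ be the element of the Weyl group
$\mathfrak S_{2m}$ of $A_{2m-1}$ which exchanges the two blocks of $m$ letters and preserves the
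order in each. In both cases $w_\a$ permutes $\D_1$ and acts on $E_0$ as the reflection in
$\bar\a$. So the group $W'$ generated by the $w_\a$ acts on $E_0$ through $W$.

\subsection{Restriction of characters}
Let $v\in E_1$ be defined by $(\a,v)=1/m$ for all $\a\in\D_1$. It is fixed by $W'$. For
$y\in\CM\otimes E_0$, define $t_y\in\Tb$ and $\hat t_y\in\hat\Tb$ by
$$\l(t_y)=e^{2\pi i(\l,y)}\quad(\l\in P),\qquad
\l(\hat t_y)=e^{2\pi i(\l,v+y)}\quad(\l\in\hat P).$$
Every element of $\Tb$ has the form $t_y$.

\begin{prop}\label{restriction}
There is a ring homomorphism $\res:\hat R\to R$ such that $\res(\chi)(t_y)=\chi(\hat t_y)$ for
all $\chi$ and $y$. It is surjective, with kernel $\aG$.
\end{prop}

\begin{proof}
Let $\Lb$ be the Levi subgroup of $\hat\Gb$ with simple roots $\D_1$. Its derived group $\Lb'$ is
a product of copies of $\SL_m$. It is the common kernel of the characters $\varpi_\a$ of $\Lb$,
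for $\a\in\D_0$, so it contains $\mu$.

In each factor, $\hat t_0\in\Lb'$ has eigenvalues $\pm i$ if $m=2$, and the three cube roots of
unity if $m=3$. It lifts the regular quasi-isolated element of \cite[Example 1.1]{Bo}. All the
fundamental characters of $\Lb'$ vanish at $\hat t_0$. So the value at $\hat t_0$ of an
irreducible character of $\Lb'$ is an integer, and this integer is zero unless the centre of
$\Lb'$ acts trivially.

The trace of $\hat t_y$ on the irreducible $\Lb$-module of highest weight $\l$ is therefore
$a_\l e^{2\pi i(\bar\l,y)}$ with $a_\l\in\ZM$. If $a_\l\ne0$, then $\l$ is congruent modulo
$\ZM\D_1$ to a weight orthogonal to $\D_1$, so $\bar\l\in P$. This defines a ring homomorphism
$\res:\hat R\to\ZM[P]$. Its image lies in $\ZM[P]^W=R$, because $W'$ fixes $v$.

If $\a\in\D_1$, then $\mu$ acts non-trivially on each $\Lb$-constituent of $\chi_\a$, so
$\res(\chi_\a)=0$. If $\a\in\D_0$, the highest weight line of $\chi_\a$ is an $\Lb$-module and
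contributes $e^{\varpi_\a}$. Every other weight is obtained from $\varpi_\a-\a$ by subtracting
simple roots, so its projection is strictly smaller than $\varpi_\a$. Thus $\res(\chi_\a)$ is a
$W$-invariant element with unique maximal term $e^{\varpi_\a}$. By
\cite[Chapter VI, \S3.4, Theorem 1]{Bk}, these $r$ elements are algebraically independent and
generate $R$.
\end{proof}

\begin{lem}\label{points}
We have $\hat t_y\in\hat\Sigma_{mk}$ if and only if $t_y\in\Sigma_k$.
\end{lem}

\begin{proof}
Put $n=k+h^\vee$, so that $mk+\hat h=mn$. We have $(\b,v)\in\frac1m\ZM$ for every simple root
$\b$ of $\hat\Gb$: for $\b\in\D_0$ the value is $0$ in case (i) and $-(m-1)/m$ in case (ii). So
$\b(\hat t_y)^{mn}=1$ for all $\b\in\hat\Phi$ if and only if $n(m\bar\a,y)\in\ZM$ for all
$\a\in\D_0$. This says that $\a(t_y)^n=1$ for every long root $\a$ of $\Gb$.

We now compare regularity. The roots of $\Lb$ take non-trivial values at $\hat t_y$. Let $\b$ be
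any other root of $\hat\Gb$. The hyperplane $\bar\b^\perp$ of $E_0$ misses the open fundamental
chamber of $W$. The same holds for all $W'$-conjugates of $\b$, so $\bar\b^\perp$ misses every
open chamber and is a reflecting hyperplane of $W$. After applying an element of $W'$, we may
therefore assume that $\b$ lies in the subsystem generated by $\D_1\cup\{\a\}$ for some
$\a\in\D_0$.

Consider the roots of this subsystem which are not roots of $\Lb$. In case (i) they are $\pm\a$,
and $\a(\hat t_y)=\a'(t_y)$. In case (ii) their values at $\hat t_y$ are the numbers
$(\zeta e^{2\pi i(\bar\a,y)})^{\pm1}$, where $\zeta$ runs over all $m$-th roots of unity. In both
cases one of these values is $1$ exactly when $\a'(t_y)=1$. Every root of $\Gb$ is
$W$-conjugate to some $\a'$, so $\hat t_y$ is regular if and only if $t_y$ is.
\end{proof}

\subsection{The fusion ideal}

\begin{theo}\label{folded}
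We have $I_k(\Gb)=\res(I_{mk}(\hat\Gb))$, so that
$$\FC_k(\Gb)\simeq\FC_{mk}(\hat\Gb)/\aG\,\FC_{mk}(\hat\Gb).$$
Moreover $I_k(\Gb)/I_k(\Gb)^2$ is a quotient of a projective $R$-module of rank $r$.
\end{theo}

\begin{proof}
Put $\hat I=I_{mk}(\hat\Gb)$ and $I=\res(\hat I)$. By Lemma \ref{points}, the set of zeros of $I$
in $\Tb$ is $\Sigma_k$. The ring $R/I$ is a quotient of $\FC_{mk}(\hat\Gb)$. So it is finite over
$\ZM$, and $\CM\otimes R/I$ is a product of copies of $\CM$. The point is to show that $R/I$ has
no torsion, including at the prime $m$.

Let $\hat\o$ be the graded projective $\hat R$-module of Proposition \ref{projective}. Then
$\hat\o/\aG\hat\o$ is a graded projective module over $\hat R/\aG=R$, a ring concentrated in
degree $0$. Its component $\o_0$ of degree $0$ is a direct summand, hence a projective $R$-module.
Theorem \ref{laced} gives surjections
$$\hat\o\longrightarrow\hat I/\hat I^2\longrightarrow I/I^2.$$
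The composite kills $\aG\hat\o$. It also kills the components of non-zero degree, since those of
$\hat I$ lie in $\aG$. So it induces a surjection $\o_0\to I/I^2$.

The rank of $\o_0$ can be computed at a single point. Choose $t_y\in\Sigma_k$ and let $\nG$ be the
maximal ideal of $\CM\otimes\hat R$ defined by $\hat t_y$. It contains $\aG$, so it is homogeneous.
It is locally generated by $\hat I$, because $\CM\otimes\hat R/\hat I$ is finite and reduced. Thus
the fibre of $\hat\o$ at $\nG$ maps onto $\nG/\nG^2$, compatibly with the gradings. Both spaces have
dimension $|\hat\D|$, so this map is bijective. The degree $0$ part of $\nG/\nG^2$ has dimension
$|\D_0|=r$. Hence $\o_0$ has rank $r$.

By Nakayama's lemma and Lemma \ref{commutative} (a), $R/I$ is torsion-free. Lemma \ref{recognize}
now gives $I=I_k(\Gb)$.
\end{proof}

\section{Complete intersections}

We can now prove Theorem \ref{main} (a).

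\subsection{Simply connected groups}
Let $\Gb$ be simply connected. By Proposition \ref{projective} and Theorems \ref{laced} and
\ref{folded}, $I_k(\Gb)/I_k(\Gb)^2$ is a quotient of a projective $R(\Gb)$-module of rank $r$. So
$I_k(\Gb)$ is generated by $r$ elements locally at each maximal ideal containing it. By
\eqref{selfdual} and Lemma \ref{commutative} (b), it is generated by $r$ elements.

\subsection{Odd special orthogonal groups}
Let $\Gb=\SO_{2r+1}$, and put $R=R(\Gb_\simp)$, $I=I_k(\Gb_\simp)$, $R_0=R(\Gb)$ and
$I_0=I_k(\Gb)$. The spin character $\chi$ is the only fundamental character of non-zero degree. So
$R=R_0\oplus R_0\chi$, and $R_0$ is the polynomial ring on $\chi^2$ and the other fundamental
characters.

Let $\mG$ be a maximal ideal of $R_0$ and let $\nG$ be a maximal ideal of $R$ above it. By the simply
connected case, $I/\nG I$ has dimension at most $r$ over $R/\nG$.

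If $\chi^2\notin\mG$, then $\chi$ is a unit of $R_\mG$, so $I_\mG=I_0\otimes_{R_0}R_\mG$. Hence
$I_0/\mG I_0$ has dimension at most $r$ over $R_0/\mG$.

If $\chi^2\in\mG$, then $R_\mG$ is local. So $I_\mG$ is generated by $r$ homogeneous elements, say
$$g_1,\dots,g_a,\ \chi g_{a+1},\dots,\chi g_r\qquad(g_i\in(R_0)_\mG).$$
Its part of degree $0$ is then generated by $g_1,\dots,g_a,\chi^2g_{a+1},\dots,\chi^2g_r$.

In both cases $(I_0)_\mG$ is generated by $r$ elements. We conclude by \eqref{selfdual} and Lemma
\ref{commutative} (b). \qed

\section{The other isogeny types}\label{others}

\begin{hypo}
In this section $\Gb$ is neither simply connected nor isomorphic to $\SO_{2r+1}$.
\end{hypo}

\subsection{A regular element with disconnected centralizer}
Let $Z\ne1$ be the kernel of $\Gb_\simp\to\Gb$. Following \cite[\S3]{Bo}, let $\AC_\Gb\simeq Z$ be
the corresponding subgroup of $W$; it permutes the $r+1$ nodes of the affine Dynkin diagram.

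By \cite[Lemma 4.1]{Bo}, the fixed space of $w\in\AC_\Gb$ has dimension one less than the number
of orbits of $w$ on these nodes. So $w$ is a reflection only if it acts on the diagram as a
transposition. By \cite[Table I]{Bo}, this happens only in types $A_1$, $B_r$ and $C_2$, where it
forces $\Gb\simeq\SO_{2r+1}$. Therefore
\begin{equation}\label{noreflection}
\text{$\AC_\Gb$ is non-trivial and contains no reflection.}
\end{equation}

Let $s\in\Tb_\simp$ be the exponential of the point of the alcove at which every simple root takes
the value $1/h$. Its affine coordinates are positive and invariant under $\AC_\Gb$. By
\cite[Proposition 3.13 and Corollary 2.8]{Bo}, $s$ has trivial stabilizer in $W$, and
$w\mapsto{}^ws\,s^{-1}$ is an isomorphism $\AC_\Gb\to Z$.

Fix a prime $p>|W|$ with $p\equiv1\bmod|Z|$, and let $\FM$ be an algebraic closure of $\FM_p$.

\begin{lem}\label{localring}
Let $q>1$ be a power of $p$ and let $k=hq-h^\vee$. Then $\FM[P/qP]^{\AC_\Gb}$ is one of the local
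rings of $\FM\otimes\FC_k(\Gb)$.
\end{lem}

\begin{proof}
Let $\OC$ be the ring of Witt vectors of $\FM$, embedded in $\CM$. The order of $s$ is prime to $p$,
so $s\in\Tb_\simp(\OC)$ and its reduction $s_0$ still has trivial stabilizer in $W$. Hence
$\Tb_\simp\to\Spec R(\Gb_\simp)$ is \'etale at $s_0$.

Let $\Tb_\simp[q]$ be the kernel of the $q$-th power map. The $\OC$-scheme $s\Tb_\simp[q]$ is local,
finite and flat, with coordinate ring $\OC[P/qP]$. By the previous paragraph, restriction
$$\OC\otimes R(\Gb_\simp)\longrightarrow\OC[P/qP]$$
is surjective.

The complex points of $s\Tb_\simp[q]$ lie in $\Sigma_k$. Conversely, the long roots span a sublattice
of $P$ of index prime to $p$, so the $p$-part of any $t\in\Sigma_k$ lies in $\Tb_\simp[q]$. The class
of $t$ reduces to that of $s_0$ exactly when the $p'$-part of $t$ is $W$-conjugate to $s$. Thus
$\OC[P/qP]$ and the local factor of $\OC\otimes\FC_k(\Gb_\simp)$ at $s_0$ are two torsion-free
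quotients of $\OC\otimes R(\Gb_\simp)$ with the same reduced generic fibre. So they coincide.

If $z={}^ws\,s^{-1}$, then $zst$ is conjugate to $s\cdot{}^{w^{-1}}t$ for all $t\in\Tb_\simp$. So $Z$
preserves this local factor and acts on it through the action of $\AC_\Gb$ on $P/qP$. Since
$p\nmid|Z|$, taking $Z$-invariants commutes with reduction modulo $p$. The invariants of
$\OC\otimes\FC_k(\Gb_\simp)$ are $\OC\otimes\FC_k(\Gb)$, which proves the lemma.
\end{proof}

\subsection{Counting relations}
The group $\AC_\Gb$ is abelian of order prime to $p$. Lift a basis of eigenvectors of $\FM\otimes P$
to eigenvectors $u_1,\dots,u_r$ in the augmentation ideal of $\FM[P/qP]$. They generate this algebra
and satisfy $u_i^q=0$. Comparing dimensions gives
$$\FM[P/qP]=\FM[u_1,\dots,u_r]/(u_1^q,\dots,u_r^q).$$
The ring of Lemma \ref{localring} is therefore $B/\bG$, where
$$B=\FM[u_1,\dots,u_r]^{\AC_\Gb},\qquad \bG=B\cap(u_1^q,\dots,u_r^q).$$
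The graded ring $B$ does not depend on $q$.

\begin{prop}\label{notci}
If $q$ is large enough, then $B/\bG$ is not a complete intersection.
\end{prop}

\begin{proof}
Let $d_i$ be the order of the character by which $\AC_\Gb$ acts on $u_i$. If $B$ were generated by
the $u_i^{d_i}$, then $\AC_\Gb$ would be the product of the groups of $d_i$-th roots of unity,
contrary to \eqref{noreflection}. So, after renumbering, there is an invariant monomial
$u^b=u_1^{b_1}\cdots u_r^{b_r}$ with $0\le b_i<d_i$ for all $i$ and $b_1>0$.

The ideal $\bG$ of $B$ is generated by monomials. Since $q\equiv1\bmod d_i$, each $u_i^{q-1+d_i}$ is
one of its minimal generators. The monomial $u_1^{q-1}u^b$ lies in $\bG$ and is divisible by none of
these. So $\bG$ needs at least $r+1$ generators, all of degree at least $q$.

Write $B=C/\jG$, where $C$ is a positively graded polynomial ring in $e$ variables. The ideal $\jG$
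has height $e-r$, so it needs at least $e-r$ generators. Take $q$ larger than their degrees, and let
$\kG$ be the kernel of $C\to B/\bG$.

The ideals $\kG$ and $\jG$ agree in degrees less than $q$, and $\kG/\jG=\bG$. So a minimal homogeneous
generating set of $\kG$ has at least $e-r$ elements of degree less than $q$, and at least $r+1$
elements of degree at least $q$. Thus $\kG$ has height $e$ and needs at least $e+1$ generators. For a
local ring, being a complete intersection does not depend on the presentation as a quotient of a
regular local ring. Hence $B/\bG$ is not one.
\end{proof}

If $\FC_k(\Gb)$ is a local complete intersection, then so is $\FM\otimes\FC_k(\Gb)$, because
$\FC_k(\Gb)$ is flat over $\ZM$. By Lemma \ref{localring} and Proposition \ref{notci}, this fails for
$k=hq-h^\vee$ whenever $q$ is a large power of $p$. This proves Theorem \ref{main} (b). \qed

\bigskip

$$\renewcommand{\arraystretch}{1.4}
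\begin{array}{|c|c|c|c|c|c|c|c|}
\hline
\Gb & \hat\Gb & \mu & m & \D_1 & \text{kind (i)} & \text{kind (ii)} & h^\vee\\
\hline
B_r\ (r\ge3) & D_{2r} & \Ker\varpi_{2r} & 2 & 1,3,\dots,2r-1 & 2r & 2,4,\dots,2r-2 & 2r-1\\
C_r\ (r\ge2) & D_{r+2} & \Ker\varpi_1 & 2 & r+1,\ r+2 & 1,\dots,r-1 & r & r+1\\
F_4 & E_7 & \text{centre} & 2 & 2,5,7 & 1,3 & 4,6 & 9\\
G_2 & E_6 & \text{centre} & 3 & 1,3,5,6 & 2 & 4 & 4\\
\hline
\end{array}$$

\begin{center}
{\sc Table I. Non-simply-laced groups as fixed loci}

\smallskip
{\small Nodes are numbered as in \cite{Bk}. Kernels are taken in the centre of $\hat\Gb$.}
\end{center}

\end{document}
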